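\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}^2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}

\begin{document}

\title[Generic Global Well-Posedness for Generalized SQG]{Long-Lived Geodesics and Generic Global Well-Posedness for the Generalized Surface Quasi-Geostrophic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inviscid generalized surface quasi-geostrophic equations describe geodesics of the right-invariant $\dot H^{-\beta/2}$ metrics on a group of area-preserving diffeomorphisms. We prove that there is $\beta_0>0$ such that, for $0<\beta\le\beta_0$, every bounded weak solution on the torus is a limit in the energy norm of smooth solutions of the same unforced equation, uniformly on any bounded time interval. It follows that the Riemannian exponential map is densely defined, and that the equation is globally well-posed for a residual set of data of finite energy. The proof steers a gas of smooth vortices by means of a single small dipole.
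\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The surface quasi-geostrophic (SQG) equation was put forward by Constantin, Majda and Tabak \cite{CMT} as a planar model for singularity formation in three-dimensional ideal fluids. It is joined to the 2D Euler equations by the family
\begin{equation}\label{gsqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{\frac\beta2-1}\theta,\qquad 0\le\beta\le1,
\end{equation}
cf.\ \cite{CCW}. Global regularity is classical for $\beta=0$, but no such theorem is available for any $\beta>0$. In a half-plane, patch solutions develop singularities for arbitrarily small $\beta$ \cite{KRYZ}. The large smooth solutions known to live for a long time are special ones, such as the rotating and travelling solutions of \cite{CCG,ADPMW}. For general data one has weak solutions \cite{Resnick,DY}, with no uniqueness theorem.

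In Arnold's framework \cite{Arnold}, the equations \eqref{gsqg} govern the geodesics of a right-invariant $\dot H^{-\beta/2}$ metric on the exact area-preserving diffeomorphisms \cite{Washabaugh,MVY}. Bauer, Heslin, Misio{\l}ek and Preston \cite{BHMP} showed that for $\beta<1$ the exponential map is Fredholm of index zero wherever it is defined, and they noted that global existence is unsettled. This leaves open how large the domain of the exponential map is. The question also bears on the Cauchy problem. By an argument of Lions \cite{Lions}, developed recently by Galeati \cite{Galeati}, the 2D Euler equations are well-posed for a residual set of data of finite energy. That argument rests on the density of data with long-lived smooth solutions, which is exactly what is missing when $\beta>0$.

In this paper we establish this density on the torus for all $\beta$ in an interval $(0,\beta_0]$. In fact every bounded weak solution is a limit in the energy norm of exact smooth solutions (Theorem \ref{main}), so that any singularity is removed by a change of the datum with arbitrarily small energy. We deduce that \eqref{gsqg} is globally well-posed for generic data in the energy space (Theorem \ref{generic}). No force, viscosity or noise is added to the equation.

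The proof replaces the weak solution by a gas of $N$ small smooth vortices. Left alone, the gas would move chaotically and its cores might collide. We hold every vortex on a prescribed path with a tiny fast dipole, which flies from one vortex to another and carries momentum between them. The whole schedule of the dipole is encoded in the initial datum. Three things have to be shown: that the cores stay smooth for polynomially many rotations, that the dipole can be aimed, and that the errors are not amplified exponentially.

Each step has precedents. Concentrated vortices are compared with point vortices in \cite{MP} for the Euler equations and in \cite{GR} for \eqref{gsqg}. Expansions around a radial core are used in \cite{DDMW}. To our recollection del Pino and Fern\'andez have given a construction of that kind for \eqref{gsqg}, and we claim no novelty for qualitative statements about a fixed number of vortices. Confinement by energy for polynomial times is due to Meyer \cite{Meyer} in the Euler case; see also \cite{YY,GS}. Control of fluids by small \emph{external} forces was studied by Shnirelman \cite{Shnirelman}, and control of point vortices by an \emph{externally driven} vortex by Dorsz and Glass \cite{DG}. Our eigenvalue count resembles the Morse index bound of \cite{BHMP} and Wegner's estimate \cite{Wegner}, and our shooting argument is a form of the method of covering relations \cite{ZG}.

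We do not reach the whole range $\beta<1$. The constant $\beta_0$ is absolute but small, and we have not computed it. The restriction arises because a core of radius $\rho$ has energy proportional to $\rho^{-\beta}$, while we need $\rho$ to be a large negative power of $N$. The results on cores in Section \ref{sec:cores} hold for every $\beta<1$.

\section{Preliminaries}

\subsection{The Energy Space and the Exponential Map}
We work on $\T=\mathbb R^2/\mathbb Z^2$ with $0<\beta<1$ and with $\theta$ of mean zero. We identify $\mathbb R^2$ with $\C$, so that $\nabla^\perp=i\nabla$. A dot denotes the real inner product, and $\{a,b\}=i\nabla a\cdot\nabla b$. The operator $(-\Delta)^{\frac\beta2-1}$, extended by zero on constants, is convolution with an even function $G$. This function is smooth away from the origin, and
\[
G(x)=c_\beta|x|^{-\beta}+g(x)\qquad\text{for }|x|<\tfrac12,
\]
where $c_\beta>0$ and $g$ is smooth and even. The \emph{energy space} $\X=\dot H^{\frac\beta2-1}(\T)$ has the norm
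\[
\norm{\theta}^2=\ip{\theta,G*\theta}=\norm{u}_{\dot H^{-\beta/2}}^2,
\]
which is the Riemannian norm of \cite{BHMP}.

A smooth datum generates a unique local smooth solution, which depends continuously on the datum and conserves $\norm\theta$. The solution persists as long as $\norm{\nabla\theta}_{L^\infty}$ is bounded \cite{CCW}. Its Lagrangian flow is the geodesic $\exp_e(tu_0)$. Thus $u_0$ is in the domain of $\exp_e$ when the solution is smooth on $[0,1]$.

\subsection{Weak Solutions}
For smooth $\varphi$ and $\theta$ we have
\[
\int\theta\,u\cdot\nabla\varphi=-\tfrac12\bigl\langle\theta,[\,i\nabla\varphi\cdot\nabla,(-\Delta)^{\frac\beta2-1}]\theta\bigr\rangle=:\mathcal B_\varphi(\theta,\theta).
\]
The commutator has order $\beta-2$, so $\mathcal B_\varphi$ extends to a bounded symmetric bilinear form on $\X$. A \emph{weak solution} is a weakly continuous curve in $\X$ such that
\[
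\tfrac{d}{dt}\ip{\theta,\varphi}=\ip{\theta,\partial_t\varphi}+\mathcal B_\varphi(\theta,\theta)
\]
for all smooth $\varphi(t,x)$. It is \emph{admissible} if $\norm{\theta(t)}\le\norm{\theta(0)}$ for all $t$, and \emph{bounded} if $\theta\in L^\infty_{t,x}$.

The map $\theta\mapsto u$ takes $L^\infty$ into $C^{1-\beta}$. Hence mollification of the velocity and compactness give a global bounded weak solution for every bounded datum, as in \cite{Resnick}. Bounded weak solutions conserve energy. Indeed, $\psi=G*\theta$ is $C^1$ and $u\cdot\nabla\psi=0$, so one may test the equation with mollifications of $\psi$ and pass to the limit.

\begin{lemma}\label{weakstrong}
If $\theta^*$ is a smooth solution on $[0,T]$, there is $C\ge1$ such that every admissible weak solution satisfies $\norm{\theta(t)-\theta^*(t)}\le C\norm{\theta(0)-\theta^*(0)}$ for $t\le T$.
\end{lemma}

\begin{proof}
Take $\varphi=G*\theta^*$. The equation for $\theta^*$ gives $\ip{\theta,\partial_t\varphi}=-2\mathcal B_\varphi(\theta,\theta^*)$, and $\mathcal B_\varphi(\theta^*,\theta^*)=0$. Hence $\frac d{dt}\ip{\theta,\varphi}=\mathcal B_\varphi(\theta-\theta^*,\theta-\theta^*)$. Now expand $\norm{\theta-\theta^*}^2$, use admissibility and apply Gronwall's inequality.
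\end{proof}

\subsection{Point Vortices}
Point vortices with circulations $\Gamma_j$ and positions $z_j$ obey $\dot z=V(z)$, where
\begin{equation}\label{pv}
\Gamma_jV_j=i\nabla_jH,\qquad H(z)=\sum_{j<l}\Gamma_j\Gamma_l\,G(z_j-z_l).
\end{equation}
The total circulation need not vanish, since it is balanced by a constant background. The \emph{separation} of $z$ is the least distance on $\T$ between two of its points. We use lifts to $\C$ freely.

\section{The Domain of the Exponential Map}

Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\beta_0>0$ with the following property. Let $0<\beta\le\beta_0$, let $\bar\theta$ be a global bounded weak solution of \eqref{gsqg} on $\T$, and let $T,\epsilon>0$. Then there is a solution $\theta\in C^\infty([0,T]\times\T)$ of \eqref{gsqg} with
\[
\sup_{0\le t\le T}\norm{\theta(t)-\bar\theta(t)}<\epsilon .
\]
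In particular, the smooth data whose solutions remain smooth on $[0,T]$ are dense in $\X$, and the domain of $\exp_e$ is dense for the Riemannian norm.
\end{theorem}

The proof occupies Sections \ref{sec:cores} and \ref{sec:gas}. We first draw the consequence for the Cauchy problem, following \cite{Lions,Galeati}.

\begin{theorem}\label{generic}
For $0<\beta\le\beta_0$ there is a dense $G_\delta$ subset $\mathcal G$ of $\X$ such that the following hold for every $\theta_0\in\mathcal G$.
\begin{enumerate}
\item There is exactly one admissible weak solution $\theta$ on $[0,\infty)$ with datum $\theta_0$.
\item It belongs to $C([0,\infty);\X)$, conserves energy, and is a locally uniform limit of smooth solutions.
\item Admissible weak solutions on $[0,T]$ whose data converge to $\theta_0$ in $\X$ converge to $\theta$ uniformly on $[0,T]$.
\end{enumerate}
\end{theorem}

\begin{proof}
For each smooth solution $\theta^*$ on $[0,k]$, take the open ball in $\X$ with centre $\theta^*(0)$ and radius $1/(kC)$, where $C$ is given by Lemma \ref{weakstrong}. The union $\mathcal U_k$ of these balls is open, and it is dense by Theorem \ref{main}. Put $\mathcal G=\bigcap_k\mathcal U_k$.

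For $\theta_0\in\mathcal G$ choose smooth solutions $\theta^k$ on $[0,k]$ whose balls contain $\theta_0$. An admissible solution starting in the $k$th ball stays within $1/k$ of $\theta^k$ up to time $k$. Since $\theta^l(0)\to\theta_0$, this applies to $\theta^l$ for large $l$. So $(\theta^l)$ is Cauchy, locally uniformly in time. Its limit is a weak solution with the properties in (2). The same observation gives uniqueness and (3).
\end{proof}

\section{Smooth Vortex Cores}\label{sec:cores}

We now show that suitably prepared concentrated vortices remain smooth for as long as they remain apart. It is essential that all bounds be polynomial.

\begin{theorem}\label{cores}
Let $0<\beta<1$. There are constants $a\ge10$ and $\Lambda_0$, with $a$ independent of $\beta$ for $\beta\le\frac14$, such that the following holds. Suppose that
\[
\Lambda\ge\Lambda_0,\qquad 0<\rho\le\Lambda^{-a},\qquad n\le\Lambda,\qquad \Lambda^{-1}\le|\Gamma_j|\le\Lambda\quad(1\le j\le n).
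\]
To each configuration $z^0$ of separation greater than $1/\Lambda$ there correspond a smooth solution $\theta=\sum_j(\theta_j-\Gamma_j)$ of \eqref{gsqg} and a curve $z(t)$ with $z(0)=z^0$. They are defined until $t=\Lambda$ or the separation of $z(t)$ equals $1/\Lambda$, whichever comes first. They satisfy
\[
\int\theta_j=\Gamma_j,\qquad 0\le\theta_j/\Gamma_j\le C\rho^{-2},\qquad \operatorname{supp}\theta_j\subset B(z_j,3\rho),\qquad |\dot z-V(z)|\le\rho^{1/2},
\]
and $z(t)$ is continuous in $(z^0,t)$.
\end{theorem}

\subsection{The Moving Frame}
Let $B_s$ be the disc of radius $s$ about the origin of the plane. Fix a smooth, radial, non-increasing function $\Theta$ with support $\overline{B_1}$ and integral one. Put $Kf=c_\beta|\cdot|^{-\beta}*f$ and $\Psi=K\Theta$. Define smooth radial functions $\Upsilon\ge0$ and $\Omega$ by $\nabla\Theta=-\Upsilon y$ and $\nabla\Psi=-\Omega y$. Then
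\begin{equation}\label{transl}
K(\Upsilon y)=\Omega y .
\end{equation}

Let $\eta_j=\eta_j(z;\cdot)$ be the time-one flow of $i\nabla h_j(z;\cdot)$, where the functions $h_j$ are supported in $B_3$ and will be chosen below. Given a curve $z(t)$, write
\[
\theta_j\bigl(t,z_j+\rho\eta_j(y)\bigr)=\Gamma_j\rho^{-2}\vartheta_j(t,y),\qquad \eps=\rho^{2+\beta},\qquad\eps_j=\eps/\Gamma_j .
\]
The transport equation for $\theta_j$ becomes $\eps_j\partial_t\vartheta_j+\{W_j,\vartheta_j\}=0$, with
\begin{equation}\label{W}
W_j=\tilde K_j\vartheta_j+\eps_j\Bigl(\rho^{-2}\phi_j(z_j+\rho\eta_j)+\rho^{-1}(i\dot z_j)\cdot\eta_j-k_j\Bigr).
\end{equation}
Here $\tilde K_j$ has kernel $c_\beta|\eta_j(y)-\eta_j(y')|^{-\beta}$. The function
\[
\phi_j=g*\theta_j+\sum_{l\ne j}G*\theta_l
\]
is the external stream function. The function $k_j$ is linear in $\dot z$ and is defined by $i\nabla k_j=(D\eta_j)^{-1}\partial_z\eta_j\,\dot z$. Stream functions are taken modulo terms independent of $y$.

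In this section the exponents $C$ in $\Lambda^C$ do not depend on $\Lambda$ or $\rho$, nor on $\beta$ when $\beta\le\frac14$. Other constants may depend on $\beta$ and are absorbed by taking $\Lambda_0$ large. For a function of $(z,y)$, with $z$ of separation greater than $1/(2\Lambda)$, we write $\cO(b)$ if each of its derivatives is bounded by $\Lambda^Cb$, with $C$ depending on the order. Only finitely many derivatives will be used, and $a$ is chosen last.

\subsection{An Almost Invariant Manifold}
Let $\varphi$ be the polar angle. We call a function \emph{non-radial} if its mean on every circle about the origin is zero. The derivative of $h_j\mapsto\tilde K_j\Theta$ at zero is
\[
h\longmapsto\{h,\Psi\}-K\{h,\Theta\}=\mathcal A\,\partial_\varphi h,\qquad \mathcal Af=\Omega f-K(\Upsilon f).
\]

\begin{lemma}\label{linear}
For every smooth non-radial $R$ on $\overline{B_2}$ there are $h\in C_c^\infty(B_3)$ and $c\in\C$, linear in $R$, such that $\mathcal A\partial_\varphi h+c\cdot y=R$ on $B_2$ and $|c|+\norm h_{C^k}\le C_k\norm R_{C^{k+2}}$.
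\end{lemma}

\begin{proof}
On the $m$th angular mode $K$ has the symmetric kernel
\[
\mathsf k_m(s,s')=c_\beta\int_{-\pi}^\pi|s-s'e^{i\varphi}|^{-\beta}\cos m\varphi\,d\varphi .
\]
Integrate by parts and use $|\sin m\varphi|<m\sin\varphi$ on $(0,\pi)$. This gives $\mathsf k_1>0$ and $|\mathsf k_m|<\mathsf k_1$ for $m\ge2$. By \eqref{transl}, $\Omega>0$ away from the origin, and differentiating \eqref{transl} gives $\Omega(0)>0$. So $\mathcal A$ is Fredholm of index zero on the non-radial functions in $L^2(B_2)$.

Suppose that $\mathcal A(f(s)e^{im\varphi})=0$ with $f$ real and $m\geq1$. Then
\[
\Omega|f|\le\int\mathsf k_1\Upsilon|f|\,s'\,ds'.
\]
By \eqref{transl}, both sides have the same integral against $\Upsilon s^2\,ds$. For $m\ge2$ this forces $\Upsilon f=0$, and hence $f=0$. For $m=1$ it forces $\Upsilon f$ to have one sign. Subtracting a multiple of $s$ so that $\int\Upsilon f\,ds=0$, we find that $f$ is a multiple of $s$. The kernel therefore consists of the linear functions.

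The range is annihilated by $\Upsilon y_1$ and $\Upsilon y_2$, so the linear functions also complement the range. We can thus solve $\mathcal Af+c\cdot y=R$. As $K$ gains a derivative, $\norm f_{H^k}\le C_k\norm R_{H^k}$. Put $h(y)=\frac1{2\pi}\int_0^{2\pi}\varphi\,f(e^{i\varphi}y)\,d\varphi$ on $B_2$, and extend $h$ by a fixed linear extension operator.
\end{proof}

\begin{lemma}\label{manifold}
For every $M\ge1$ there are $h_j=\cO(\eps)$ and $\tilde V=V+\cO(\rho)$ with the following property. If $\vartheta_l=\Theta$ for all $l$ and $\dot z=\tilde V(z)$, then on $B_2$
\[
W_j=\Psi_j+R_j,\qquad \Psi_j\text{ radial},\qquad\Psi_j-\Psi=\cO(\eps),\qquad R_j=\cO(\eps^M).
\]
\end{lemma}

\begin{proof}
Whenever $h_j=\cO(\eps)$ and $\tilde V=V+\cO(\rho)$, we have
\begin{equation}\label{cancel}
\nabla\phi_j(z_j+\rho\eta_j)+i\tilde V_j=\cO(\rho).
\end{equation}
So the bracket in \eqref{W} is $\cO(1)$ and $W_j-\Psi=\cO(\eps)$. For $M=1$ we may therefore take $h_j=0$ and $\tilde V=V$.

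Suppose that the non-radial part of $W_j$ is $R_j=\cO(\eps^M)$. Solve $\mathcal A\partial_\varphi h_j'+c_j\cdot y=-R_j$ by Lemma \ref{linear}. Replace $h_j$ by $h_j+h_j'$ and $\tilde V_j$ by $\tilde V_j-i\rho c_j/\eps_j$. The change in $\tilde V$ is $\cO(\rho\eps^{M-1})$. The terms of \eqref{W} change as follows.
\begin{itemize}
\item The term $\tilde K_j\Theta$ changes by $\mathcal A\partial_\varphi h_j'+\cO(\eps^{M+1})$, by Taylor's formula.
\item The new velocity contributes $c_j\cdot\eta_j=c_j\cdot y+\cO(\eps^{M+1})$.
\item The change of $\eta_j$ inside the bracket contributes $\cO(\eps^{M+1})$, by \eqref{cancel}.
\item The gradient of $\phi_j$ changes by $\cO(\rho\eps^M)$, and $k_j$ changes by $\cO(\eps^M)$. Each contributes $\cO(\eps^{M+1})$.
\end{itemize}
The new non-radial part is therefore $\cO(\eps^{M+1})$.
\end{proof}

\subsection{Stability and Regularity}
The last inequality in the next lemma is a stability estimate of the type proved in \cite{YY}.

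\begin{lemma}\label{coercive}
Let $\vartheta$ be a rearrangement of $\Theta$, supported in $B_2$, with $\int y\,\vartheta=0$. Put $f=\vartheta-\Theta$ and $J=\int|y|^2f$. Then, for smooth radial $\psi$,
\[
\norm f_{L^2}^2\le CJ,\qquad\Bigl|\int\psi f\Bigr|\le\norm{\nabla^2\psi}_{L^\infty(B_2)}J,\qquad -\int\Psi f-\frac12\int fKf\ge cJ .
\]
\end{lemma}

\begin{proof}
For $0<s<\max\Theta$ let $\{\Theta>s\}=B_{r_s}$ and $E_s=\{\vartheta>s\}$. These sets have equal measure, so
\[
\int\psi f=\iint(\psi(y)-\psi(r_s))(1_{E_s}-1_{B_{r_s}})\,dy\,ds,\qquad J=\iint_{E_s\triangle B_{r_s}}\bigl||y|^2-r_s^2\bigr|\,dy\,ds .
\]
This gives the second inequality. The first follows from $|\Theta(y)-s|\le C\bigl||y|^2-r_s^2\bigr|$, because $|\Theta(y)-s|$ has integral $\frac12\norm f_{L^2}^2$ over the same region.

The last expression in the lemma equals $\frac12\int(\Theta K\Theta-\vartheta K\vartheta)$. For small $c$ the kernel $c_\beta s^{-\beta}+cs^2$ decreases on $(0,4]$. Apply the Riesz rearrangement inequality \cite[Theorem 3.7]{LL} to this kernel, extended by a constant. Since $\iint|y-y'|^2(\vartheta\vartheta-\Theta\Theta)=2J$, the claim follows.
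\end{proof}

\begin{proof}[Proof of Theorem \ref{cores}]
Put $\alpha=\frac{1+\beta}2$ and fix $M$ with $(M-2)\frac{1-\alpha}2\ge13$. Use the frame of Lemma \ref{manifold}, and start from $\vartheta_j(0)=\Theta$. We argue on a time interval on which
\begin{equation}\label{boot}
\operatorname{supp}\vartheta_j\subset B_{3/2},\qquad\norm{\nabla\vartheta_j}_{L^\infty}\le\eps^{-2}.
\end{equation}
Write $f_j=\vartheta_j-\Theta$ and $e_j=i\eps_j\rho^{-1}(\dot z_j-\tilde V_j(z))$. Since \eqref{W} is affine in $(\vartheta,\dot z)$,
\[
W_j=S_j+e_j\cdot y+E_j,\qquad S_j=\Psi_j+\tilde K_jf_j .
\]
Here $E_j$ is the sum of $R_j$, a term $\cO(\eps|e|)$ which is linear in $e$, and the contribution of the $f_l$ to $\eps_j\rho^{-2}\phi_j$.

\emph{Choice of $z(t)$.} We define $z(t)$ by the condition
\begin{equation}\label{modulation}
e_j+\int(\nabla S_j+\nabla E_j)\,\vartheta_j=0 .
\end{equation}
This is a linear system for $e$ whose matrix is close to the identity, so it is an ordinary differential equation for $z$. It states that $\int\nabla W_j\,\vartheta_j=0$, and hence $\int y\,\vartheta_j$ stays zero. Let $J_j$ be as in Lemma \ref{coercive}, and put $\mathcal F^2=\sum_jJ_j$.

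Each $f_l$ has zero mass and zero first moment, and $\eta_l=y+\cO(\eps)$. So the contribution of the $f_l$ to any derivative of $\phi_j$ is at most $\Lambda^C\rho^2\mathcal F$. Therefore
\begin{equation}\label{E}
\norm{\nabla E_j}_{C^1(B_2)}\le\Lambda^C\bigl(\eps^M+\eps|e|+\eps\rho\mathcal F\bigr).
\end{equation}
Next write $S_j=K\vartheta_j+(\Psi_j-\Psi)+(\tilde K_j-K)f_j$. We have $\int\nabla K\vartheta_j\,\vartheta_j=0$ by antisymmetry and $\int\nabla(\Psi_j-\Psi)\,\Theta=0$ by radial symmetry. The kernel of $\nabla(\tilde K_j-K)$ is bounded by $\Lambda^C\eps|y-y'|^{-1-\beta}$, which is integrable. With \eqref{modulation} this gives
\begin{equation}\label{S}
\Bigl|\int\nabla S_j\,\vartheta_j\Bigr|\le\Lambda^C\eps\mathcal F,\qquad |e|\le\Lambda^C(\eps\mathcal F+\eps^M).
\end{equation}
In particular $|\dot z|\le\Lambda^C$.

\emph{Energy estimate.} Let $\mathcal D_j=-\int\Psi_jf_j-\frac12\int f_j\tilde K_jf_j$. By Lemma \ref{coercive}, replacing $(\Psi_j,\tilde K_j)$ by $(\Psi,K)$ changes $\mathcal D_j$ by at most $\Lambda^C\eps J_j$. So $\mathcal D_j\ge cJ_j$. By the same lemma, the time derivatives of $\Psi_j$ and $\tilde K_j$ contribute at most $\Lambda^C\eps J_j$ to $\dot{\mathcal D}_j$. The rest of $\dot{\mathcal D}_j$ is
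\[
-\int S_j\,\partial_t\vartheta_j=-\eps_j^{-1}\int\{e_j\cdot y+E_j,\,S_j\}\,\vartheta_j .
\]
The part containing $e_j\cdot y$ is estimated by \eqref{S}. Since $\int\{E_j,\Psi_j\}\Theta=0$, the other part is at most $\Lambda^C\eps^{-1}\norm{\nabla E_j}_{L^\infty}\mathcal F$. Altogether,
\[
\frac d{dt}\sum_j\mathcal D_j\le\Lambda^C\bigl(\rho\mathcal F^2+\eps^{M-1}\mathcal F\bigr).
\]
As $\mathcal D_j(0)=0$ and $t\le\Lambda$, we obtain $\mathcal F\le\Lambda^C\eps^{M-1}\le\eps^{M-2}$ when $a$ is large.

\emph{Regularity.} Interpolation with \eqref{boot} gives
\[
\norm{f_j}_{C^\alpha}\le C\norm{f_j}_{L^2}^{\frac{1-\alpha}2}\norm{f_j}_{C^1}^{\frac{1+\alpha}2}\le C\eps^{11}.
\]
Since $\alpha>\beta$, the operator $\tilde K_j$ maps $C^\alpha$ to $C^2$. Hence $\vartheta_j$ is transported by a field $\eps_j^{-1}(i\nabla\Psi_j+b_j)$ with $\norm{b_j}_{C^1(B_2)}\le\eps^{10}$.

The flow $\Phi$ of $\eps_j^{-1}i\nabla\Psi_j$ rotates each circle, through an angle whose $C^2$ norm is at most $\Lambda^C/\eps$. So $\norm{\Phi^{\pm1}}_{C^k}\le(\Lambda^C/\eps)^k$ for $k=1,2$. The function $\vartheta_j\circ\Phi$ is transported by $\eps_j^{-1}(D\Phi)^{-1}b_j\circ\Phi$, whose $C^1$ norm is at most $\Lambda^C\eps^6$. It follows that $\operatorname{supp}\vartheta_j\subset B_{5/4}$ and $\norm{\nabla\vartheta_j}_{L^\infty}\le\Lambda^C/\eps$.

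This improves \eqref{boot}, so the solution continues smoothly for as long as claimed. Finally, $|\dot z-V(z)|\le\Lambda^C\rho\le\rho^{1/2}$. The continuity of $z$ follows from continuous dependence of smooth solutions on their data.
\end{proof}

\begin{corollary}
For every $0<\beta<1$, $T>0$ and $s<-1$, the smooth data whose solutions remain smooth on $[0,T]$ are dense in $\dot H^s(\T)$.
\end{corollary}

\begin{proof}
Measures $\Gamma\sum_j(\delta_{z_j}-1)$ with distinct $z_j$ are dense in $\dot H^s$. Equal point vortices never collide, because $H$ is conserved. Let $\rho\to0$ in Theorem \ref{cores} and use Gronwall's inequality.
\end{proof}

To reach the energy space we may not let $\rho\to0$ with the number of vortices fixed. This is the purpose of the next section.

\section{Steering a Gas of Vortices}\label{sec:gas}

Fix $\beta\le\frac14$, a bounded weak solution $\bar\theta$, and $T>1$. As $T$ is arbitrary, it suffices to prove Theorem \ref{main} on $[0,T-1]$. We let $N\to\infty$ and set
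\begin{gather*}
A=2\norm{\bar\theta}_{L^\infty}+1,\qquad\Gamma=A/N,\qquad\sigma=N^{-1/40},\\
r=N^{-m},\qquad\delta=r^{3/2},\qquad d=r^{20},\qquad\Lambda=d^{-2},\qquad\rho=\Lambda^{-a}.
\end{gather*}
Here $m$ is a large absolute constant. We assume that $\beta\le\beta_0:=1/(4000\,am)$, which means that
\begin{equation}\label{smallbeta}
\rho^{-\beta}\le N^{1/100}.
\end{equation}
Constants in $O(\cdot)$ may depend on $\beta$, $\bar\theta$ and $T$. We write $\tO(b)$ for a quantity bounded by $N^Cb$ for large $N$, where $C$ is absolute and \emph{independent of $m$}. We choose $m$ larger than a fixed multiple of all the exponents $C$ which occur. From now on $H$ denotes the Hamiltonian \eqref{pv} of $N$ vortices $x_1,\dots,x_N$, each of circulation $\Gamma$.

A \emph{lane} $e=(j,n)$, with $j\ge2$ and $n\in\mathbb Z^2$, is the segment from $x_1$ to $x_j+n$. Its vector is $\ell_e(x)=x_j+n-x_1$. We also use one \emph{idle lane} $e_0$, from $x_1$ to $x_1+1$. An \emph{obstacle} for a segment is any lift of any of the $N$ vortices, other than the two endpoints.

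\subsection{A Weakly Forced Gas}

\begin{lemma}\label{plan}
For large $N$ there is a $C^1$ curve $\bar x:[0,T]\to\C^N$, with $\dot{\bar x}_j=O(1)$, which has the following properties.
\begin{enumerate}
\item Its separation is at least $N^{-2}$.
\item $\Gamma\dot{\bar x}=i\nabla H(\bar x)+iF$, where $\sum_jF_j=0$ and $\sum_j|F_j|\le\sigma$.
\item $\bigl|2H(\bar x(t))-\norm{\bar\theta(0)}^2\bigr|\le\sigma$.
\item $\Gamma\sum_j\delta_{\bar x_j(t)}-A\to\bar\theta(t)$ in the dual of $C^1$, uniformly in $t$.
\item The times at which some lane of length in $[1,3]$ has an obstacle within distance $3r$ form a set of measure at most $N^3r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=\bar\theta+A$ and $h=N^{-1/16}$. Let $q_h$ and $(q\bar u)_h$ be mollifications at scale $h$ by a non-negative kernel, and let $v=(q\bar u)_h/q_h$. Then $\partial_tq_h+\operatorname{div}(q_hv)=0$ and $\int q_hv=0$. Since $A/2\le q\le2A$ and $\bar u$ is bounded in $C^{1-\beta}$,
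\[
v-\bar u=O(h^{1-\beta}),\qquad\nabla v=O(h^{-\beta}),\qquad\norm v_{C^4}=O(h^{-4}).
\]
Let $x_j(t)$ be trajectories of $v$ issued from independent random points with law $q_h(0)/A$. At every time they are independent with law $q_h(t)/A$. We estimate three expectations.

First let $\mu=\Gamma\sum_j\delta_{x_j}-q_h$. Its Fourier coefficients and their time derivatives are centred sums of independent variables. Hence $\mathbb E\sup_t|\hat\mu(k)|=O((1+|k|)N^{-1/2})$.

Next let $\chi$ be a radial cutoff equal to one on $B_1$ and supported in $B_2$. Using differences on $\T$, put
\[
Z=\Gamma^2\sum_{j\ne l}\chi\Bigl(\frac{x_j-x_l}{2h}\Bigr)|x_j-x_l|^{-1-\beta}.
\]
Then $\mathbb EZ=O(h^{1-\beta})$, and the bound on $\nabla v$ gives $\mathbb E|\dot Z|=O(h^{1-2\beta})$. So $\mathbb E\sup_tZ=O(N^{-1/32})$.

Finally, at a given time, a lane of length in $[1,3]$ passes within $3r$ of a given obstacle with probability $O(r)$. This includes obstacles which are lifts of its own endpoints. So the set in (5) has expected measure $O(N^2r)$.

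By Markov's inequality there is a sample for which (5) holds and, at all times,
\[
Z\le N^{-0.03},\qquad\Bigl|\int\varphi\,d\mu\Bigr|\le N^{-0.49}\norm\varphi_{C^4}.
\]
The bound on $Z$ gives (1). The mean velocity $\bar v=\frac1N\sum_jv(x_j)=A^{-1}\int v\,d\mu$ is $O(N^{-1/5})$. Put $\bar x_j=x_j-\int_0^t\bar v$. Then (4) holds, and the forces defined by (2) have sum zero.

Split $G=\chi(\cdot/h)G+G^{\rm far}$. The first part contributes $O(Z)$ to $\sum_j|F_j|$ and to $H$. Since $\norm{G^{\rm far}}_{C^5}=O(h^{-6})$, we have
\begin{align*}
i\Gamma\sum_l\nabla G^{\rm far}(x_j-x_l)&=v(x_j)+O(N^{-0.04}),\\
\Gamma^2\sum_{j,l}G^{\rm far}(x_j-x_l)&=\norm{\bar\theta(t)}^2+O(N^{-0.04}).
\end{align*}
These give (2) and (3), because $\bar\theta$ conserves energy.
\end{proof}

\subsection{The Averaged System and its Jacobi Equation}
The dipole will consist of two vortices $z_\pm$ with circulations $\pm\kappa$. Put $w=z_+-z_-$. To leading order it has energy $-c_\beta\kappa^2|w|^{-\beta}$ and travels in the direction $iw$.

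Let $E=H(\bar x(0))-100\sigma/\beta$. Conservation of energy will make the size, impulse and speed of the dipole equal to the functions $D$, $P$ and $U$ defined by
\[
c_\beta\kappa^2D(x)^{-\beta}=H(x)-E,\qquad P=\kappa D,\qquad U=\beta c_\beta\kappa D^{-1-\beta}.
\]
They satisfy
\begin{equation}\label{PU}
\nabla P=-\nabla H/U,\qquad PU=\beta(H-E).
\end{equation}
We fix $\kappa$ by requiring $D(\bar x(0))=d$. Then $\kappa^2\asymp\sigma d^\beta$, and \eqref{smallbeta} shows that
\[
\lambda:=\Gamma/\kappa\to0,\qquad\lambda\ge1/N .
\]
Within distance $3\delta$ of the curve $\bar x$ we have $d/2\le D\le2d$ and $1/U=\tO(d)$. There the derivatives of $P$ up to order three are $\tO(d)$, and $1/P=\tO(1/d)$.

We now distribute the force $F$ over the lanes. For each $t$ and $j\ge2$, take four lanes $(j,n)$ whose vectors lie in the unit squares centred at $\pm2$ and $\pm2i$. The convex hull of their directions contains $B_{1/3}$. Hence these lanes carry measurable weights $f^0_e(t)\ge0$ and $f^1_e(t)\ge\sigma/N$ such that, at $\bar x(t)$,
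\[
-\sum_ef^0_e\nabla|\ell_e|=F,\qquad\sum_ef^1_e\nabla|\ell_e|=0,\qquad\sum_ef_e^0\le3\sigma,\qquad\sum_ef^1_e\le16\sigma .
\]
The equation for the first vortex follows from the others, because $\sum_jF_j=0$.

For $0\le s\le1$ put $f_e=f_e^0+sf^1_e$. Give the idle lane the weight which makes
\begin{equation}\label{normal}
\sum_ef_e(t)|\ell_e(\bar x(t))|=\beta\bigl(H(\bar x(t))-E\bigr).
\end{equation}
The right side is at least $99\sigma$ and the other lanes contribute at most $57\sigma$, so this weight is positive. Define
\[
\mathcal H_s(t,x)=-\frac{P(x)}{P(\bar x(t))}\sum_ef_e(t)|\ell_e(x)| .
\]
By \eqref{PU} and \eqref{normal}, $\nabla\mathcal H_s=\nabla H+F$ at $\bar x(t)$. So $\bar x$ solves the \emph{averaged system} $\Gamma\dot x=i\nabla\mathcal H_s(t,x)$ for every $s$. We use the free parameter $s$ to make its Jacobi equation non-degenerate.

Divide $[0,T]$ into equal intervals $[t_p,t_{p+1}]$ of length $\tau\asymp d^{1/2}$. Put $\mathcal Q_s(t)=\nabla^2\mathcal H_s(t,\bar x(t))$. Let $\Pi_p$ be the propagator of $\Gamma\dot\xi=i\mathcal Q_s\xi$ from $t_p$ to $t_{p+1}$.

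\begin{lemma}\label{gap}
For some $s\in[0,1]$ there is a linear map $\mathscr S$ which assigns to each sequence $(y_p)$ in $\C^N$ a solution $(\xi_p)$ of $\xi_{p+1}=\Pi_p\xi_p+y_p$ with
\[
\max_p|\xi_p|=\tO\Bigl(\sum_p|y_p|\Bigr).
\]
\end{lemma}

\begin{proof}
The value and the gradient of $\sum_ef_e|\ell_e|$ at $\bar x(t)$ do not depend on $s$, and $|\ell_{e_0}|$ is constant. Hence $\mathcal Q_s=\mathcal Q_0-s\mathcal P$, where $\mathcal P=\sum_ef^1_e\nabla^2|\ell_e|$. These symmetric matrices are $\tO(1)$ and annihilate translations. So they take values in $\mathcal Z=\{\sum_j\xi_j=0\}$. For $\xi\in\mathcal Z$,
\[
\xi\cdot\mathcal P\xi=\sum_{e=(j,n)}f_e^1\frac{\bigl((\xi_j-\xi_1)\cdot i\ell_e\bigr)^2}{|\ell_e|^3}\ge\frac{c\sigma}N\sum_j|\xi_j-\xi_1|^2\ge\frac{c\sigma}N|\xi|^2 .
\]

Consider $\mathcal L_s=-i\Gamma\partial_t-\mathcal Q_s=\mathcal L_0+s\mathcal P$ on the real Hilbert space $L^2([0,T];\mathcal Z)$, with periodic boundary conditions. It is self-adjoint with compact resolvent, and so is $\mathcal P^{-1/2}\mathcal L_0\mathcal P^{-1/2}$. Take the span of the eigenvectors of the latter with eigenvalues in $[-2,2]$, and apply $\mathcal P^{-1/2}$ to it. On the resulting space $\norm{\mathcal L_0\xi}_{L^2}\le2\norm{\mathcal P}_{L^\infty}\norm\xi_{L^2}$, so that $\lVert\dot\xi\rVert_{L^2}=\tO(\norm\xi_{L^2})$. Counting Fourier modes, we see that this space has dimension $\tO(1)$. Hence for some $s\in[0,1]$ the point $-s$ is at distance at least $N^{-C}$ from the spectrum. For this $s$, the inverse of $\mathcal L_s$ has norm $\tO(1)$.

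Given $(y_p)$, let $Y(t)=\sum_{t_{p+1}\le t}y_p$ and $\xi=Y+\mathcal L_s^{-1}\mathcal Q_sY$. This function solves the Jacobi equation between the nodes and jumps by $y_p$ at $t_{p+1}$. Its second summand is $\tO(\norm Y_{L^\infty})$ in $H^1$, and therefore in $L^\infty$. Take $\xi_p=\xi(t_p)$.
\end{proof}

We fix this $s$ and drop it from the notation.

\subsection{The Itinerary}
During the $p$th interval the dipole is to make
\[
n_e=\Bigl\lfloor\int_{t_p}^{t_{p+1}}\frac{f_e(t)}{2P(\bar x(t))}\,dt\Bigr\rfloor
\]
round trips along each lane $e$. Every trip begins and ends at the first vortex, so the lanes may be taken in any fixed order.

Call the interval \emph{bad} if, in the configuration $\bar x(t_p)$, a lane in use has an obstacle within distance $2r$. By Lemma \ref{plan}(5), the bad intervals have total length at most $N^3r$. We reroute each such lane as follows. It has $O(N)$ obstacles nearby, so there is $r'\in[r,2r]$ such that no obstacle is at a distance in $(r',r'+rN^{-2}]$ from it. Replace the lane by the broken line which passes, in order, through the obstacles within distance $r'$.

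The straight pieces of the resulting route will be called \emph{legs}. Because the separation is at least $N^{-2}\gg r$, each leg has length between $N^{-2}$ and $4$, and has no obstacle within distance $rN^{-2}$. Let $L_e(x)$ be the total length of the legs which replace $e$. For $|x-\bar x(t_p)|\le2\delta$,
\begin{equation}\label{broken}
\bigl|L_e-|\ell_e|\bigr|+\bigl|\nabla L_e-\nabla|\ell_e|\bigr|=\tO(r1_{\rm bad}),
\end{equation}
where $1_{\rm bad}$ is one on bad intervals and zero otherwise. The itinerary is now a fixed list of legs. There are $\tO(\tau/d)$ of them in each interval and $\tO(1/d)$ in all.

\subsection{Scattering of the Dipole}
Apply Theorem \ref{cores} to the $N+2$ vortices $(x,z_+,z_-)$. As long as their separation exceeds $d^2$ and $t\le\Lambda$, they obey the point vortex equations with an error of at most $d^{10}$. We shall use nothing about this error except its size and the continuity of the motion in the initial configuration.

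Relative to a \emph{target} $x_*$, which is a lift of some $x_j$, put
\[
\zeta=\zeta_1+i\zeta_2=\frac{x_*-\frac12(z_++z_-)}w,\qquad r_\pm=|\zeta\mp\tfrac12|,
\]
\[
Q=\frac{\frac12-\zeta}{r_+^{2+\beta}}+\frac{\frac12+\zeta}{r_-^{2+\beta}},\qquad \Xi_0=\zeta_1-\frac1\beta\bigl(r_+^{-\beta}-r_-^{-\beta}\bigr).
\]
At infinity $Q=O(|\zeta|^{-2})$ and $\Xi_0-\zeta_1=O(|\zeta|^{-1})$. Fix $b_*$ so large that $|Q|\le\frac14$ and $|\Xi_0-\zeta_1|\le\frac14$ when $|\zeta|\ge b_*-1$.

An \emph{arrival} at $x_*$ is a state with $\zeta=b+id^{-1/2}$, where the \emph{impact parameter} $b$ lies in $[-b_*,b_*]$. At an arrival we use the corrected positions
\[
X=x+\lambda^{-1}w\,\mathbf e_j ,
\]
where $\mathbf e_j$ is the $j$th coordinate vector of $\C^N$.

The initial configurations are indexed by
\[
\pi=(\xi,b)\in S_0=\{|\xi|\le\delta\}\times[-b_*,b_*].
\]
To $\pi$ we assign the arrival at $x_1$ with $X=\bar x(0)+\xi$, with $iw=D(X)$, and with impact parameter $b$.

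At an arrival with $|w|\asymp d$ and $X$ within $3\delta$ of the curve $\bar x$, the interaction energy between the dipole and the gas is $\tO(d^{1/2})$. While the separation is at least $cd$ and $t=\tO(1)$, the Hamiltonian of the $N+2$ vortices varies by $\tO(d^8)$. So at each such arrival
\begin{equation}\label{size}
|w|=D(X)\bigl(1+\tO(d^{1/2})\bigr).
\end{equation}

The next lemma says that a vortex, however weak, can send the dipole in any direction.

\begin{lemma}\label{scatter}
Consider a leg in the $p$th interval, with vector $\ell(x)$. Let $S\subset S_0$ be compact. Suppose that for each $\pi\in S$ the motion reaches an arrival at the start of the leg, at a time $\tO(1)$ which is continuous in $\pi$. Suppose that at this arrival $|X-\bar x(t_p)|\le2\delta$, that \eqref{size} holds, and that $iw$ is within angle $\frac1{10}$ of a direction independent of $\pi$.

Then there is a continuous function $B:S\to[-2b_*,2b_*]$ which equals $\pm2b_*$ wherever the impact parameter equals $\pm b_*$. Where $|B|\le b_*$, the motion continues, with separation at least $cd$, to an arrival at the end of the leg with impact parameter $B$. This arrival is continuous in $\pi$ and satisfies \eqref{size}, and at it $iw$ is within angle $\frac1{10}$ of $\ell(\bar x(t_p))$. The increments between the two arrivals are
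\begin{equation}\label{increment}
\Delta t=\frac{|\ell(X)|}{U(X)}+\tO(r^{-3}d^{3/2}),\qquad\Gamma\Delta X=-i\nabla(P|\ell|)(X)+\tO(r^{-3}d^{3/2}).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the encounter.} Rescale time by $d\tilde t=\beta c_\beta\kappa|w|^{-2-\beta}dt$, so that $dt/d\tilde t=\tO(d^2)$. Apart from the singular parts of their mutual interactions, $z_+$, $z_-$ and $x_*$ move in a common field whose $C^1$ norm is $\tO(1)$. While $r_\pm\ge c$ and $|w|\asymp d$, a direct computation gives
\begin{equation}\label{three}
\begin{split}
w'/w&=-i\lambda Q+\tO(d^2),\\
\zeta'&=i(Q-1)+O\bigl(\lambda/(1+|\zeta|)\bigr)+\tO\bigl(d^2(1+|\zeta|)\bigr).
\end{split}
\end{equation}
Without the $\tO$ terms this is the planar three-vortex system. That system conserves its energy and $\sum\Gamma_j\Gamma_l|z_j-z_l|^2$. Equivalently, it conserves $|w|^2(1+2\lambda\zeta_1)$ and
\[
\Xi=\frac1{2\lambda}\log(1+2\lambda\zeta_1)+\frac1{\beta\lambda}\log\bigl(1-\lambda(r_+^{-\beta}-r_-^{-\beta})\bigr).
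\]

Choose $c$ so small that $|\Xi_0|\ge b_*+\frac34$ on the boundary of the region $\{|\zeta_1|\le b_*+1,\ r_\pm\ge c\}$. In this region $\Xi=\Xi_0+O(\lambda)$. During a rescaled time $O(d^{-1/2})$, the $\tO$ terms change $\Xi$ by $\tO(d)$, and they change the other integral by a factor $1+\tO(d)$. So $\zeta$ stays in the region and $|w|$ changes by a factor $1+o(1)$. Outside the strip $|\zeta_2|<b_*$ we have $\zeta_2'\le-\frac12$. Hence $\zeta$ enters the strip once, and it can leave only transversally through the bottom.

Let $\tilde T$ be the rescaled time spent in the strip. We stop if $\tilde T$ reaches $20/\lambda$. Otherwise we follow the motion to the \emph{departure}, at which $\zeta_2=-d^{-1/2}$. In the strip $\operatorname{Re}Q=1+\zeta_2'+O(\lambda)$, and outside it $\int|Q|\,d\tilde t=O(1)$. By \eqref{three}, $w$ has therefore turned clockwise through the angle
\begin{equation}\label{angle}
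\lambda\tilde T+o(1).
\end{equation}

The increment of $\arg(\zeta-\frac12)$ up to the departure is close to an odd number of half-turns. Call the passage \emph{direct} if it is close to one clockwise half-turn. This property is locally constant on the open set $\{\tilde T<20/\lambda\}$. If $b=\pm b_*$, then $|\zeta_1|\ge b_*-1$ throughout, so $\tilde T=O(1)$. The passage is direct for $b=b_*$ and is not direct for $b=-b_*$.

The encounter lasts a real time $\tO(d^{3/2})$. The singular interactions do not change $x_*+\lambda^{-1}w$. So this quantity, and the positions of the other vortices of the gas, change by $\tO(d^{3/2})$.

\emph{Step 2: the flight.} Measure the clockwise angle from the fixed incoming direction to $\ell(\bar x(t_p))$ so that it lies in $[3,10]$. This fixes a continuous real determination of the \emph{overshoot} $\omega$. By this we mean the angle through which $iw$ has turned, at the departure, beyond the direction from the dipole to the next target. By \eqref{angle}, $\omega<-1$ if $\tilde T=O(1)$, and $\omega>1$ if $\tilde T\ge19/\lambda$.

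Suppose that $|\omega|\le d^{1/4}$. Recall that $d^{1/4}$ and $\delta$ are much smaller than $rN^{-2}$. As long as the dipole keeps its velocity up to a relative error $d^{1/4}$, it stays at distance at least $rN^{-2}/2$ from all obstacles. It recedes from the old target and approaches the new one at a speed comparable to $U$. We follow it until $\zeta_2$, now taken relative to the new target, equals $d^{-1/2}$. This takes a time $\tO(d)$.

The obstacles produce a velocity gradient $\tO(r^{-3})$ at the dipole. The distance from the dipole to either target is at least $cd^{1/2}$, and
\[
\int\operatorname{dist}^{-2-\beta}dt=\tO(d^{1/2}).
\]
Hence $w$ and the velocity of the dipole change by a relative amount $\tO(r^{-3}d^{1/2})$. This is much smaller than $d^{1/4}$, which justifies the assumption on the velocity. The same bounds show that the dipole displaces each vortex of the gas by $\tO(r^{-3}d^{3/2})$, and that $\zeta_2$ crosses the level $d^{-1/2}$ transversally. At the crossing $\zeta_1$ has a value $\tilde b$ with
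\begin{equation}\label{aim}
|w|\,\tilde b=-|\ell|\sin\omega+\tO(r^{-3}d^{1/2}).
\end{equation}

\emph{Step 3: the function $B$.} If the passage is direct and $|\omega|\le d^{1/4}$, let $B$ be $\tilde b$ truncated to $[-2b_*,2b_*]$. If it is direct and $\omega<-d^{1/4}$, let $B=2b_*$. In all other cases let $B=-2b_*$.

By \eqref{aim} these definitions agree at $\omega=\pm d^{1/4}$. Near a parameter for which we stopped, $\tilde T\ge19/\lambda$, so $B=-2b_*$ there. Thus $B$ is continuous. Steps 1 and 2 show that $B=\pm2b_*$ when $b=\pm b_*$.

\emph{Step 4: the increments.} Suppose that $|B|\le b_*$. The flight ends in an arrival with $|w|\asymp d$, so \eqref{size} holds. By \eqref{aim}, the value of $w$ during the flight satisfies
\[
\kappa w=-iP(X)\,\ell/|\ell|+\tO(r^{-3}d^{3/2}).
\]
This gives the direction of $iw$ and the formula for $\Delta t$. If $j'$ is the index of the new target, Steps 1 and 2 give
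\[
\Gamma\Delta X=i\nabla H(X)\,\Delta t+\kappa w(\mathbf e_{j'}-\mathbf e_j)+\tO(r^{-3}d^{3/2}).
\]
By \eqref{PU}, the two main terms are $-i|\ell|\nabla P$ and $-iP\nabla|\ell|$, up to the same error.
\end{proof}

Suppose now that the dipole completes all the legs of the $p$th interval. Let $X_p$ and $X_{p+1}$ be the corrected positions at its first and last arrivals. Put $\xi_p=X_p-\bar x(t_p)$, and suppose that $|\xi_p|\le\delta$. Each leg moves $X$ by $\tO(d)$. So $X$ stays within $\tO(\tau)\ll\delta$ of $X_p$, and the hypotheses of Lemma \ref{scatter} pass from each completed leg to the next.

Sum \eqref{increment} over the legs. Using \eqref{broken}, the definition of $n_e$, and $r^{-3}d^{1/2}=r^7$, we find
\[
\Gamma(X_{p+1}-X_p)=i\int_{t_p}^{t_{p+1}}\nabla\mathcal H(t,X_p)\,dt+\tO\bigl(\tau(r^7+r1_{\rm bad})\bigr).
\]
Subtract the averaged equation for $\bar x$ and expand to first order. As $\delta^2=r^3$, we obtain
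\begin{equation}\label{recursion}
\xi_{p+1}=\Pi_p\xi_p+y_p,\qquad|y_p|\le\bar y_p:=N^C\tau(r^3+r1_{\rm bad}),\qquad\sum_p\bar y_p=\tO(r^2).
\end{equation}
In the same way, \eqref{PU} and \eqref{normal} show that these legs take a real time
\begin{equation}\label{clock}
\tau\bigl(1+\tO(r)\bigr).
\end{equation}

\subsection{The Choice of the Initial Datum}

\begin{lemma}\label{shoot}
For some $\pi\in S_0$ the dipole completes the whole itinerary, with $|\xi_p|\le\delta$ for every $p$.
\end{lemma}

\begin{proof}
Number the legs $0,\dots,k_*-1$. We define compact sets $S_0\supset S_1\supset\cdots$ inductively. On $S_k$, let $b_k(\pi)$ be the impact parameter at the start of leg $k$, and let $B_k$ be the function given by Lemma \ref{scatter}. If leg $k$ does not end an interval, put $S_{k+1}=\{|B_k|\le b_*\}$. If it ends the $p$th interval, then \eqref{recursion} defines a continuous function $y_p(\pi)$ on $\{|B_k|\le b_*\}$. In that case let $S_{k+1}$ be the subset on which also $|\xi_{p+1}|\le\delta$. We must show that $S_{k_*}$ is not empty.

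By Tietze's theorem, each $y_p$ extends continuously to $S_0$ with $|y_p|\le\bar y_p$. Likewise there are continuous functions $\hat B_k$ on $S_0\times[-b_*,b_*]$ with
\[
\hat B_k(\pi,b_k(\pi))=B_k(\pi)\quad(\pi\in S_k),\qquad\hat B_k(\pi,\pm b_*)=\pm2b_*\quad(\pi\in S_0).
\]
These two conditions are compatible by Lemma \ref{scatter}. By Lemma \ref{gap} and \eqref{recursion}, every term of the sequence $\mathscr Sy(\pi)$ is $\tO(r^2)$, and so has norm at most $\delta$.

Consider points $(\xi,c_0,\dots,c_{k_*-1})$ of $\{|\xi|\le\delta\}\times[-b_*,b_*]^{k_*}$. Put $\pi=(\xi,c_0)$ and $c_{k_*}=0$. Define a continuous self-map of this set by
\[
\xi\mapsto(\mathscr Sy(\pi))_0,\qquad c_k\mapsto c_k-\hat B_k(\pi,c_k)+c_{k+1},\ \text{ truncated to }[-b_*,b_*].
\]
It has a fixed point by Brouwer's theorem. The boundary values of $\hat B_k$ exclude $c_k=\pm b_*$ at a fixed point. So $\hat B_k(\pi,c_k)=c_{k+1}$ for all $k$.

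We claim that $\pi\in S_k$ and $b_k(\pi)=c_k$ for all $k$. This is true for $k=0$. If it holds for $k$, then $B_k(\pi)=c_{k+1}\in[-b_*,b_*]$, so leg $k$ is completed with the required impact parameter. Suppose that this leg ends the $p$th interval. The true deviations $\xi_0,\dots,\xi_{p+1}$ solve the same recursion as $\mathscr Sy(\pi)$ and have the same initial value. The two sequences therefore coincide, and $|\xi_{p+1}|\le\delta$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\theta$ be the solution given by Theorem \ref{cores} for the configuration in Lemma \ref{shoot}. The separation stays above $cd>1/\Lambda$ throughout the itinerary. By \eqref{clock}, the itinerary lasts a time $T+\tO(r)$. So $\theta$ is smooth on $[0,T-1]$, and there $x(t)-\bar x(t)=\tO(r)$.

Since $\kappa\to0$, Lemma \ref{plan}(4) shows that $\theta(t)-\bar\theta(t)\to0$ in the dual of $C^1$, uniformly in $t$. As $G*\bar\theta(t)$ is bounded in $C^1$,
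\[
\ip{\theta(t),G*\bar\theta(t)}\longrightarrow\norm{\bar\theta(t)}^2=\norm{\bar\theta(0)}^2
\]
uniformly in $t$.

It remains to compute the energy of $\theta$, which is conserved. At $t=0$ the interactions between distinct cores contribute $2E+o(1)$. By Lemma \ref{plan}(3) this equals $\norm{\bar\theta(0)}^2+o(1)$. By \eqref{smallbeta}, the self-energies of the cores contribute
\[
O\bigl((N\Gamma^2+\kappa^2)\rho^{-\beta}\bigr)=O\bigl(N^{-1/40+1/100}\bigr)=o(1).
\]
Hence $\norm{\theta(t)}\to\norm{\bar\theta(0)}$. Expanding the square gives $\sup_t\norm{\theta(t)-\bar\theta(t)}\to0$ as $N\to\infty$.

The density statements follow because bounded data are dense in $\X$ and each of them has a bounded weak solution.
\end{proof}

Several questions remain. The first is whether Theorems \ref{main} and \ref{generic} hold for all $\beta<1$, the range in which the exponential map is Fredholm \cite{BHMP}. Theorem \ref{cores} already covers that range, so what is needed is a way of steering the gas with much larger cores. At $\beta=1$ the interpolation step in the proof of Theorem \ref{cores} also fails. Finally, our smooth solutions depend on $T$ and have very large derivatives. We do not know whether data with smooth solutions for \emph{all} time are dense in $\X$, nor whether long-lived data are dense in $L^2$.

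\end{document}
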